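# The Size Distribution of High-Temperature Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number density of the high-temperature graphs of the square-lattice Ising model is determined size by size. At the critical point it is obtained up to constant factors and equals $n^{-27/11+o(1)}$ for every even size $n$. Above the critical temperature it is cut off by a line tension that vanishes with exponent $11/8$.

*Keywords:* geometrical phase transition, Fisher exponent, cluster update, Ising model

## 1. Prelude

Many phase transitions can be pictured as a proliferation of geometrical objects. In Fisher's droplet theory [1], the transition is read off from a single function, the number density of objects of a given size. An algebraic factor accounts for their entropy. An exponential factor accounts for their cost, which disappears at the critical point.

Janke and Schakel [2] applied this picture to the closed graphs of the high-temperature (HT) expansion of the square-lattice Ising model. They simulated two finite-size observables, assumed the droplet form, and inferred its exponents $\tau_{\rm G}=2.458(5)$ and $\sigma_{\rm G}=0.732(6)$. These agree with the values $27/11$ and $8/11$ implied by the Coulomb-gas dimension $11/8$ [3,4]. Rigorous work has since advanced (i) at the critical point and (ii) near it:

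(i) The critical graphs, viewed as domain walls on the dual lattice, converge to SLE$_3$ and CLE$_3$ [5,6], which have dimension $11/8$ [7]. Their arm exponents are known [8,9].

(ii) The graphs percolate precisely below the Curie temperature [10]. Scaling relations hold for the near-critical Fortuin-Kasteleyn (FK) model [11], and a near-critical interface has recently been shown to be absolutely continuous with respect to SLE$_3$ [12].

These results concern the shape of the graphs. To our knowledge, neither factor of the droplet form has been established for their number of bonds. Moreover, the usual method, developed for percolation [13], counts objects of size *at least* $n$. It leaves open how their weight is shared among individual sizes.

In this paper, we prove two-sided bounds for each individual size, uniformly as the critical point is approached from above. They give both droplet exponents without any scaling assumption. The main step is an update that attaches a large loop to a given graph at bounded cost. It rests on the even-subgraph coupling of Grimmett and Janson [14]. The idea of resampling a cluster in many separate regions, to spread or steer its size, was used for percolation by van den Berg and Conijn [15]. Here it is carried out on all scales and in a dependent model, so that it resolves single bonds.

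## 2. Entropy and Line Tension

Let $\beta\le\beta_c$, $t=\beta_c-\beta$ and $v=\tanh\beta$. The HT representation gives weight $v^{|\eta|}$ to each set $\eta$ of bonds in which all sites have even degree. We write $P_\beta$ for its infinite-volume limit with free boundary, and $P=P_{\beta_c}$. By duality, $\eta$ is the set of domain walls of an Ising model on the plaquettes, at the coupling $\beta^*$ with $e^{-2\beta^*}=v$.

A *graph* is a connected component of $\eta$, so walls that touch at a site count together. Its size is its number of bonds, an even number $n\ge4$. If $\Gamma$ is the graph through a fixed bond at the origin, the number of graphs of size $n$ per site is
$$l_n(\beta)=\frac2n\,P_\beta(|\Gamma|=n).$$
The droplet form asserts that $l_n\propto n^{-\tau_{\rm G}}e^{-\theta n}$ with $\theta\propto t^{1/\sigma_{\rm G}}$.

Let $\Lambda_R(x)$ be the box of radius $R$ around $x$, and $\Lambda_R=\Lambda_R(0)$. Let $p(r,R)$ be the critical probability that $\eta$ connects $\Lambda_r$ to $\partial\Lambda_R$. Put
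$$p(R)=p(1,R),\qquad s(R)=R^2p(R),\qquad r_n=\min\{R:s(R)\ge n\}.$$

**Theorem 1.** *There are constants $c,C>0$ such that, for every even $n\ge4$,*
$$\frac{c}{n\,r_n^2}\le l_n(\beta_c)\le\frac{C}{n\,r_n^2}.$$
*In particular, $l_n(\beta_c)=n^{-27/11+o(1)}$.*

**Theorem 2.** *For every $\varepsilon>0$ there are $C,t_0>0$ such that, for all $0\le t\le t_0$ and all even $n\ge4$,*
$$C^{-1}n^{-27/11-\varepsilon}\exp\!\big(-n\,t^{11/8-\varepsilon}\big)\le l_n(\beta)\le C\,n^{-27/11+\varepsilon}\exp\!\big(-n\,t^{11/8+\varepsilon}\big).$$
*The line tension $\theta=-\lim n^{-1}\log l_n$, taken along even $n$, exists and equals $t^{11/8+o(1)}$ as $t\downarrow0$.*

Below, $c$ and $C$ are positive constants that may change from line to line, and $\asymp$ means equality up to such constants. Lengths are rounded to integers. Sections 3–5 are at $\beta_c$.

## 3. Arms and Mass

We use four published results on the critical model.

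**(F1)** In the FK-Ising model, a topological rectangle of bounded extremal length is crossed with probability bounded below, for every boundary condition. The same holds for dual crossings [16, Theorem 1.1].

**(F2)** The probability that $2j$ disjoint nearest-neighbor spin paths of alternating sign cross $\Lambda_R\setminus\Lambda_r$ is $(r/R)^{(16j^2-1)/24+o(1)}$ as $R/r\to\infty$. It is quasi-multiplicative in $(r,R)$ [8], [9, Theorem 1.1 and Section 3].

**(F3)** With plus boundary spins, the leftmost interface loops converge to CLE$_3$, whose loops are simple. With probability tending to one, every macroscopic interface loop, however it turns at sites of degree four, is uniformly close to a leftmost loop and differs from it only in pieces of vanishing diameter [6].

**(F4)** With plus spins on $\partial\Lambda_d$, the nearest-neighbor correlation at the center exceeds its bulk value by at most $C/d$ [17].

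We also need a standard mixing property. For every event $B$ determined in $\Lambda_r$,
$$P(B\mid\eta\text{ outside }\Lambda_{2r})\asymp P(B).\tag{1}$$
To see this, compare the law of the spins in $\Lambda_r$ under any boundary condition on $\Lambda_{2r}$ with their law under the plus condition. By the FKG lattice condition, the likelihood ratio is decreasing. It therefore lies between $c_0$ and $1/c_0$, where $c_0$ is the ratio of the annulus partition functions with opposite and with equal boundary spins. This ratio is the wired FK probability that the annulus is not crossed, which is bounded below by (F1).

A *dual circuit* is a closed nearest-neighbor path of plaquettes. Its sign changes are the occupied bonds that it crosses. Let $A_4(r,R)$ be the event that every dual circuit in $\Lambda_R$ around $\Lambda_r$ has at least four sign changes. Two distinct graphs crossing the annulus force $A_4(r,R)$, since each crosses every such circuit a positive even number of times.

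**Lemma 1.** *We have*
$$P(A_4(r,R))\le C(r/R)^{5/2},\qquad \frac{p(R)}{p(r)}\asymp p(r,R)=(r/R)^{5/8+o(1)}.$$
*In particular, $s(R)=R^{11/8+o(1)}$ and*
$$c(R/r)^{5/4}\le s(R)/s(r)\le C(R/r)^{3/2}\qquad(r\le R).\tag{2}$$

*Proof.* The spins flanking an occupied path may be joined only diagonally, so (F2) does not apply directly. Call a site *pinched at scale $\rho$* if it is not enclosed, within distance $\rho$, by a dual circuit with at most two sign changes.

For fixed $\varepsilon$, with probability tending to one no site of $\Lambda_R$ is pinched at scale $\varepsilon R$. This is clear for sites that do not lie on a macroscopic graph. For the others, apply (F3) to an Euler tour of the graph. By (1) and spin-flip symmetry, (F3) holds in the plane for both leftmost and rightmost loops. These two loops share one bond shortly before the site and another shortly after it. Between these bonds, the nearest-neighbor plus path along one loop and the nearest-neighbor minus path along the other close up into the required circuit.

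A diagonal step through an unpinched site can be removed from a path of plaquettes. Replace the excursion of the path inside the enclosing circuit by the arc of that circuit with fewer sign changes. This moves the path by $O(\rho)$ and does not increase its number of sign changes.

Fix a large $M$, and let minus spins alone connect diagonally. By planar duality, $\Lambda_{Mr/2}\setminus\Lambda_{2r}$ contains either four alternating arms or a circuit with at most two sign changes. Remove the diagonal steps in either case. The arms keep their order, since minus paths cannot cross the plus arms. Then (F2) gives
$$\limsup_{r\to\infty}P(A_4(r,Mr))\le M^{-21/8+o(1)}.$$
Multiplying over separated annuli with (1) proves the first bound.

Let $p^*(r,R)\le p(r,R)$ be the two-arm probability in (F2), and $g(R)=p(r,R)/p^*(r,R)$, with $g=1$ for $R\le r$. Call a dyadic $k$ bad if some site of $\Lambda_{2k}\setminus\Lambda_k$ is pinched at scale $k/10$. This has probability at most $Ck^{-1/2}$. Beyond the last bad scale, the two paths flanking an occupied crossing can be made nearest-neighbor. Splitting at that scale, (1) and quasi-multiplicativity give
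$$g(R)\le C+C\sum_{k\le R\ \rm dyadic}k^{-1/2}g(k/8).$$
The weights are summable, so $g$ is bounded by Gronwall's inequality. The remaining claims follow from (F2). ∎

Call a bond *long at scale $L$* if its graph reaches distance $L$ from it. Let $X_L$ count such bonds in $\Lambda_L$. Tile the lattice by boxes of side $L$. An *animal* is a set of these boxes connected through sides or corners.

**Lemma 2.**

(a) *$EX_L\asymp s(L)$ and $E\exp(cX_L/s(L))\le2$.*

(b) *For large $L$, with probability at least $c$, the box $\Lambda_L$ contains a whole graph with at least $c\,s(L)$ bonds and height at least $cL$.*

(c) *If the root bond of $\Gamma$ is chosen uniformly in a fixed box of side $L$, then for every event $B$ depending on $\eta$,*
$$P(\text{root long at scale }L,\ B)\le C\,p(L)\,P(B)^{1/2}.$$
*Consequently, for $n\ge s(R)$,*
$$P(|\Gamma|\ge n,\ \Gamma\subset\Lambda_R)\le C\,p(R)\,e^{-cn/s(R)}.\tag{3}$$

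(d) *There is $\delta_0>0$ with the following property. Declare each box bad according to an event of probability at most $\delta_0$, determined within distance $4L$ of its center. Then, except with probability $Ce^{-k}$, every animal of $k'\ge k$ boxes through a given box has at least $k'/2$ good boxes and at most $Ck's(L)$ long bonds.*

*Proof.* (a) The mean is immediate from Lemma 1. Given $k$ bonds in $\Lambda_L$, let $d_i\ge1$ be the distance from the $i$-th to the nearest other one. By (1) and (2), all are long with probability at most $\prod_iCp(L)(L/d_i)^{3/4}$.

There are at most $k^k$ nearest-neighbor maps. With consistent tie-breaking, each component of such a map consists of trees attached to one mutual pair. Sum over positions, starting from the leaves. A tree vertex contributes $\sum(L/d)^{3/4}\le CL^2$, and a pair contributes $CL^2\sum(L/d)^{3/2}\le CL^4$. Hence $EX_L^k\le(Ck\,s(L))^k$.

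(b) Take $L'=\lambda L$. By (a), $X_{L'}\ge c\,s(L')$ with probability bounded below. If more than $C\rho^{-2}$ graphs contribute to $X_{L'}$, two of them meet the same box of side $\rho L'$. By Lemma 1 this has probability at most $C\rho^{1/2}$. Also, a contributing graph leaves $\Lambda_L$ with probability at most $C\lambda^{1/2}$. Choose $\rho$ and $\lambda$ small. Rotation symmetry converts diameter into height.

(c) The probability is at most $CL^{-2}E[X_L1_B]$, so Cauchy–Schwarz and (a) give the first claim. If $\Gamma$ has radius of order $R'$ and at least $n$ bonds, a box of side $CR'$ contains $n$ bonds that are long at scale $cR'$. Take this as $B$ and sum over dyadic $R'\le R$ to obtain (3).

(d) There are at most $C^{k'}$ such animals. Divide the boxes into a bounded number of classes whose members are far apart. By (1), a given animal is half bad with probability at most $2^{k'}(C\delta_0)^{ck'}$. By (1), (a) and Hölder's inequality, its number $X$ of long bonds satisfies $Ee^{cX/s(L)}\le C^{k'}$. A union bound finishes the proof. ∎

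## 4. Cluster Update

A *cell* of scale $L$ is an annulus $\{x:L\le|x-z|_\infty\le3L\}$ with the bonds that it spans. Its *strands* are the components of $\eta$, restricted to the cell, that contain a boundary site. Isolated boundary sites are included. The *pattern* is the partition of the boundary sites into strands.

A strand *crosses* if it joins the inner and outer boundaries. Number the crossing strands $1,\dots,J$ by a rule depending only on the pattern. Let $Y_j$ be the size of the $j$-th. Let $\mathcal F_j$ consist of $\eta$ outside the cell, the pattern, and all strands except the $j$-th. Put
$$\varphi_j(u)=E[e^{iuY_j}\mid\mathcal F_j].$$

This function is determined in $\Lambda_{4L}(z)$. Since the lattice is bipartite, $\mathcal F_j$ fixes the parity of $Y_j$. All bonds of a crossing strand are long, so $Y_j/s(L)$ has bounded moments. Finally, $J$ is tight uniformly in $L$. Indeed, all crossing strands meet the midline $|x-z|_\infty=2L$, and two of them meet the same box of side $\rho L$ there with probability at most $C\rho^{3/2}$.

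A plaquette update changes a size by a bounded amount. To produce fluctuations of order $s(L)$, we reverse a whole FK cluster of dual spins.

**Lemma 3.** *For every $\delta>0$ there are $a>0$ and $L_0$ such that, for $L\ge L_0$, with probability at least $1-\delta$ every crossing strand has both of the following properties, where $s=s(L)$.*

(i) *For some $y$, $P(Y_j\le y\mid\mathcal F_j)\ge a$ and $P(y+as\le Y_j\le s/a\mid\mathcal F_j)\ge a$.*

(ii) *The conditional law of $Y_j$ charges two values that differ by $2$.*

*Proof.* Let $G$ be the following event, which depends only on the strands.

- Every $w$ on the midline has a dual circuit in $\Lambda_{L/2}(w)$, around $\Lambda_{3\rho L}(w)$, that crosses at most two strand bonds.
- No strand meets any box of radius $\rho'L$ centered at a point of $(\rho L/4)\mathbb Z^2$ within distance $L/2$ of the midline.
- Every crossing strand has at most $As$ bonds.

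Lemmas 1 and 2 give $P(G^c)\le C(\rho^{3/2}+\rho^{-2}\rho'^{1/2}+e^{-cA})$, which can be made arbitrarily small. In this proof, constants may depend on $\rho,\rho',A$. We show that, for all $y$,
$$P(G,\ Y_j\ge y\mid\mathcal F_j)\le C\,P(Y_j\ge y+cs\mid\mathcal F_j).\tag{4}$$

*A loop to attach.* Condition on strands satisfying $G$. Let $w$ be a midline site of the $j$-th strand, and let $D$ be the inside of its circuit. Each piece of a strand in $D$ must leave $D$ through a positive even number of bonds. So there is only one piece, and it has two exit bonds. Denote it, with these bonds, by $\kappa$.

After a rotation, $\kappa$ contains a path in $\Lambda_{\rho L}(w)$ from $w$ to the top side. The upper half of that box contains one of the strand-free boxes $Q$, which the path passes, say, on the left. Let $Q'$ be the concentric box with a quarter of the radius. By (1) and Lemma 2(b), with conditional probability at least $c$, $Q'$ contains a whole graph with at least $cs$ bonds and height at least $cL$. Condition on a given such $K$ being a graph of $\eta$.

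*Bridges.* Form $\omega$ by adding to $\eta$ each bond of the cell independently with probability $v$. The joint weight of $(\eta,\omega)$ depends only on $\omega$. Hence, given $\omega$, the configuration $\eta$ is uniform among the subgraphs with the prescribed boundary parities [14]. Given the strands and $K$, the unoccupied bonds touching them belong to $\omega$ independently with probability $v$. On the rest of the cell, $\omega$ is the critical FK-Ising model with free boundary.

Let $m$ be a large constant. Choose $4m+4$ consecutive rows that meet $K$ from a fixed grid of spacing $cL/m$. In each, draw the segment from the leftmost site of $K$ leftward to the first site of $\kappa$. Consecutive segments bound quadrilaterals in the face $\Phi$ between $\kappa$ and $K$. Each quadrilateral contains $cL/m$ disjoint rows of length at most $L$ joining $\kappa$ to $K$, so its extremal length is bounded. At most one of them meets $\partial D$. Keep $2m+1$ consecutive ones that do not.

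Require an $\omega$-path from $\kappa$ to $K$ in each odd quadrilateral. In each even one, require a path of plaquettes from a bond of $\kappa$ to a bond of $K$ that crosses no bond of $\omega$. In the $i$-th even quadrilateral, also require a vertical dual crossing of the rectangle $S_i$ that it cuts out of $Q$ to the left of $Q'$.

All of this has probability at least $c$. This follows from (F1) applied successively, the FKG inequality within each even quadrilateral, and a bounded number of prescribed bonds at the ends of each crossing.

Let $F_i$ be the dual cluster of $\omega$ containing the $i$-th path of plaquettes. It is the only dual cluster that crosses $S_i$ horizontally. The *update* reverses the spins on $F_i$, that is, it replaces $\eta$ by $\eta\,\triangle\,\partial F_i$. Since $F_i$ is determined by $\omega$ and $S_i$, this is a measure-preserving involution. It is extended by the identity when there is no such unique cluster in the interior of the cell. The rectangles $S_i$ range over a bounded family.

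*What is lost.* Let $T$ and $T'$ be the boundaries of $\Phi$ along $\kappa$ and $K$. They repeat no bond, because an even graph has no bridges. The trail $T'$ is closed, and $T$ is either closed or joins the two exit bonds. The two $\omega$-paths next to $F_i$ cut out arcs $T_i\subset T$ and $T_i'\subset T'$, which are bond-disjoint for different $i$. The update removes no bond of $\kappa\cup K$ outside these two arcs.

Call a bond of $\kappa$ *retained* if it is connected in $\kappa\setminus T_i$ to a bond of $T\setminus T_i$, and *lost* otherwise. Define the same notions for $K$, using $T'$.

Each bond is lost for at most one $i$. This is clear for bonds of $T$. Any other bond lies in a component of $\kappa\setminus T$ that touches some bond of $T$, and it is retained unless that bond belongs to $T_i$. The same argument applies to $K$.

Discard the at most two indices that lose an exit bond. Among the others, some $i$ loses at most
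$$\frac{As+|K|}{m-2}\le\frac{|K|}2$$
bonds, provided $m$ is large. Perform this update. The two exit bonds remain connected, by parity. Hence the retained part of $\kappa$ stays in the $j$-th strand, and neither the pattern nor any other strand changes.

*What is gained.* The retained part of $K$ is connected, and it now belongs to the $j$-th strand. Otherwise a dual circuit of constant sign would separate it from the retained part of $\kappa$. Such a circuit must meet every path of plaquettes joining the two parts, even a path with diagonal steps.

Say the plaquettes on the $\Phi$ side of $T$ had sign plus. Then all the clusters $F_1,\dots,F_m$ had sign plus, and so did the $\Phi$ side of $T'$. For $i'\ne i$, the cluster $F_{i'}$ still gives a plus path between the retained parts. A minus path runs along the far side of $T$, through the reversed $F_i$, and along the far side of $T'$. The circuit cannot meet both. Thus $Y_j$ has increased by at least $|K|/2\ge cs$.

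Given the strands, the number of graphs $K$ for which the construction succeeds has mean at least $c$. Its second moment is bounded, by (1) and Lemma 2(a). So with conditional probability at least $c$, one of boundedly many measure-preserving maps raises $Y_j$ by $cs$ and fixes the data in $\mathcal F_j$. This proves (4).

*Property (i).* Suppose that $P(G\mid\mathcal F_j)\ge3/4$ and $E[Y_j\mid\mathcal F_j]\le A's$. Take $y$ to be a conditional median. Then (4) and Markov's inequality give (i). Since $J$ is tight, both assumptions hold for all $j$ with probability at least $1-\delta$, once $P(G^c)$ is small and $A'$ is large.

*Property (ii).* Take a configuration in $G$ and erase the loops of the cell that are not strands. Let $w_0$ be a strand site nearest, in Euclidean distance, to the center $x$ of $Q$. It lies on $\kappa$. By symmetry, assume $x-w_0=(d_1,d_2)$ with $d_1\ge d_2\ge0$. For large $L$, $d_1$ is large.

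If $d_1\ge d_2+2$, then $w_0$ has an occupied vertical bond. The other two sites of the plaquette to its right are closer to $x$, hence unoccupied. Flipping that plaquette adds two bonds.

If $d_1\le d_2+1$, we can attach at $w_0$ the boundary of a $1\times1$ or a $2\times1$ rectangle pointing toward $x$. This adds four or six bonds. In both cases the data in $\mathcal F_j$ are unchanged. ∎

## 5. Fourier Smoothing

The fluctuations found in Lemma 3 can be added over many cells. Given a tiling by boxes of side $\ell$, mark each box independently with probability $1/2$. Keep those marked boxes that have no other mark within distance $10\ell$. The cells of scale $\ell$ centered at kept boxes are disjoint. Among any fixed $k$ boxes, at least $ck$ are kept, except with probability $e^{-ck}$.

Consider a graph, or a strand of a larger cell, that is specified by a site outside these cells. Reveal the marks, $\eta$ outside the cells, and all patterns. This determines which strands belong to the object. In each cell where it has a crossing strand, choose the first one and reveal the other strands. Reveal the remaining cells completely.

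The cells are conditionally independent. Hence the size of the object is now a known number plus a sum of independent variables, each with a characteristic function $\varphi_j$ as in Section 4. We call this *resampling*.

**Lemma 4.** *For a cell of scale $L$ and $0<|u|\le\pi/2$, put $\gamma(u)=C\exp[-c(|u|s(L))^{2/3}]$. There is an event $B_u$, determined in the cell, with $P(B_u)\le\gamma(u)$, such that every crossing strand satisfies*
$$|\varphi_j(u)|\le\gamma(u)+P(B_u\mid\mathcal F_j).$$

*Proof.* Apply Lemma 3 with $\delta=\delta_0$. Let $\ell\ge L_0$ be the largest scale with $|u|s(\ell)\le a$, or let $\ell=L_0$ if there is none.

For independent copies $Y,Y'$ we have $1-|\varphi(u)|^2=E[1-\cos u(Y-Y')]$. In the first case, property (i) therefore gives $|\varphi(u)|\le1-c$ at scale $\ell$. In the second case $|u|$ is bounded below, and property (ii) gives the same bound because only finitely many conditional laws occur at scale $L_0$. Call a box of side $\ell$ good if all crossing strands of its cell obey this bound.

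By (2), $L/\ell\ge c(|u|s(L))^{2/3}$. If $L/\ell$ is bounded, there is nothing to prove. Otherwise let $B_u$ be the event that some animal in the middle third of the large cell, with at least $cL/\ell$ boxes, is more than half bad. Lemma 2(d) gives $P(B_u)\le Ce^{-cL/\ell}$.

Outside $B_u$, the $j$-th strand visits at least $cL/\ell$ good boxes and crosses their cells. Except with probability $e^{-cL/\ell}$, a fixed fraction of these boxes is kept. Resample the strand in the kept cells of the middle third. The revealed information includes $\mathcal F_j$, and the resulting characteristic function is a product with at least $cL/\ell$ factors of modulus at most $1-c$. Averaging given $\mathcal F_j$ proves the bound. ∎

Put
$$Z=s(L)\int_{-\pi/2}^{\pi/2}\big(\gamma(u)+1_{B_u}\big)\,du.$$
Minkowski's inequality gives $EZ^2\le C$. Fourier inversion on the parity class of $Y_j$ gives
$$\max_mP(Y_j=m\mid\mathcal F_j)\le E[Z\mid\mathcal F_j]/s(L).\tag{5}$$

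For lower bounds we need more. With $s=s(L)$, call a nonnegative integer variable $Y$ of fixed parity *$A$-smooth* if
$$EY^3\le As^3,\qquad\int_{-\pi/2}^{\pi/2}|\varphi|\le\frac As,\qquad|\varphi(u)|\le1-\frac{\min(1,u^2s^2)}A\quad(|u|\le\pi/2).$$

**Lemma 5.**

(a) *There is $A$ such that, for large $L$, with probability at least $1-\delta_0$ all the conditional laws of the $Y_j$ are $A$-smooth.*

(b) *There is $c_1=c_1(A)>0$ such that, for large $k$, a sum of $k$ independent $A$-smooth variables takes each value of the right parity within $c_1ks$ of its mean with probability at least $c(k)/s$.*

*Proof.* (a) The first two conditions follow from Markov's inequality, Lemma 4 and tightness of $J$. They imply $|\varphi_j'|\le Cs$. So if $|\varphi_j(u_0)|>1/2$ for some $|u_0|\ge M/s$, the integral of $s|\varphi_j|$ over $M/(2s)\le|u|\le\pi/2$ is at least $c$. By Lemma 4, this has small probability when $M$ is large.

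We may thus assume $|\varphi_j|\le1/2$ for $M/s\le|u|\le\pi/2$. Iterating the inequality $1-|\varphi(2u)|^2\le4(1-|\varphi(u)|^2)$ gives the third condition at smaller $|u|$.

(b) The variances are of order $s^2$ and the third moments are $O(s^3)$. Hence there are $b,B>0$ such that $Y-EY$ lies in each of $[bs,Bs]$ and $[-Bs,-bs]$ with probability at least $b$.

Set aside $I$ of the variables. The usual proof of the local limit theorem applies uniformly to their sum. The third moments give the Gaussian approximation for $|u|\le c/s$, and the other frequencies contribute at most $(1-c)^{I-1}A/s$. For a large constant $I$, their sum therefore takes every admissible value within $Bs$ of its mean with probability at least $c/s$.

Let $k\ge2I$. Reveal the other variables one by one, requiring each deviation to lie in whichever of the two intervals points toward the target. With probability at least $b^k$, their total deviation ends within $Bs$ of any prescribed number of modulus at most $bks/2$. The $I$ variables supply the remainder. ∎

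## 6. Change of Temperature

Well inside the correlation length, the critical estimates survive a change of temperature. We bound covariances by boundary influences, as in [11]. The logarithmic cost of the specific heat, which [12] removes for a single interface, is harmless here.

**Lemma 6.** *Let $\varepsilon>0$, let $R$ be large, and let $t\le R^{-1-\varepsilon}$. Given any configuration outside $\Lambda_R$, let $\mu_\beta$ and $\mu$ be the laws inside at $\beta$ and at $\beta_c$. Then $\int(d\mu_\beta/d\mu)^2d\mu\le2$, and every event $B$ satisfies*
$$\mu_\beta(B)\le2\mu(B)+e^{-R^{\varepsilon/2}},\qquad\mu(B)\le2\mu_\beta(B)+e^{-R^{\varepsilon/2}}.$$

*Proof.* Work with the dual spins at coupling $b$. Let $\mathcal E_e$ be the product of the two spins separated by the bond $e$. Let $I_b(d)$ be the largest difference between its expectations under two boundary conditions on $\Lambda_d(e)$.

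By Ginibre's inequality, the plus condition maximizes this expectation. At criticality, the deficit relative to the plus condition on $\Lambda_{d/2}(e)$ is thus a nonnegative function of the spins on that boundary. Its bulk mean is at most $C/d$ by (F4). By (1), so is its mean under any condition on $\Lambda_d(e)$. Hence $I_{\beta_c}(d)\le C_0/d$.

Suppose that $I_b(d)\le2C_0/d$ for all $d\le R$. Consider any box of radius at most $R$ with any boundary condition, and write $d_e$ for the distance from $e$ to its boundary. Conditioning outside disjoint boxes around $e$ and $f$ gives
$$|{\rm Cov}(\mathcal E_e,\mathcal E_f)|\le\frac{C}{\min(d_e,|e-f|)\,\min(d_f,|e-f|)},$$
where distances below $1$ are replaced by $1$.

Summing over $f$ shows that, at the center of a box of radius $d$, $|\partial_b\langle\mathcal E_e\rangle|\le C\log2d$. By continuity in $b$, our assumption therefore persists, with strict inequality, throughout $|b-\beta_c|\le c/(R\log R)$. Summing over both $e$ and $f$ gives in this range
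$$\partial_b^2\log Z_b\le V:=CR^2\log^2R,$$
where $Z_b$ is the partition function of the box.

Let $\Delta=\beta^*-\beta_c\le Ct$. For $1\le m\le2R^{\varepsilon/2}$, Taylor's formula yields
$$\int(d\mu_\beta/d\mu)^m\,d\mu_\beta\le\exp\!\big[m(m+1)\Delta^2V/2\big]\le2.$$
The same holds with the two measures exchanged. The case $m=1$ is the first claim. For the largest $m$, Markov's inequality shows that the density exceeds $2$ with probability at most $2^{1-m}\le e^{-R^{\varepsilon/2}}$. This gives the other two claims. ∎

## 7. Results

**Proof of Theorem 1, upper bound.** Let $E_R$ be the event that $\Gamma$ reaches $\partial\Lambda_R$. On $E_{3R}$, the graph has a crossing strand in the cell of scale $R$ centered at the origin. Resample it. By (5) and (1),
$$P(|\Gamma|=n,\ E_{3R}\mid\eta\text{ outside }\Lambda_{6R})\le\frac{C\,E[Z1_{E_{R/2}}]}{s(R)}\le\frac{C\,p(R)}{s(R)}=\frac C{R^2}.\tag{6}$$

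For graphs of smaller radius, use the event $H_R=E_{12R}\setminus E_{24R}$ and the two disjoint cells of scales $R$ and $4R$, with variables $Z$ and $Z'$. If $|\Gamma|=n$, one of the two chosen strands has at most $n/2$ bonds. The rest of $\Gamma$ then has at least $n/2$ bonds, and this event and $H_R$ are known when that strand is resampled. Thus
$$P(|\Gamma|=n,\ H_R)\le\frac C{s(R)}\,E\big[(Z+Z')\,1_{\{|\Gamma|\ge n/2\}}1_{H_R}\big]\le\frac C{R^2}\,e^{-cn/s(R)}.$$
The last step uses Cauchy–Schwarz, the bound $E[(Z+Z')^21_{E_{R/2}}]\le Cp(R)$, and (3). When $n<2s(24R)$, the bound $P(H_R)\le Cp(R)$ replaces (3).

Sum over dyadic $R\le r_n$ using (2), and add (6) at $R$ of order $r_n$. This gives $P(|\Gamma|=n)\le Cr_n^{-2}$.

**Proof of Theorem 1, lower bound.** Note that $p(r_n)/n\asymp r_n^{-2}$. We show that weight spreads from a window of sizes to every size nearby.

*Claim.* There is $c_2>0$ such that, for every $w>0$, there is $w'>0$ with the following property for large $n$. If
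$$P\big(n\le|\Gamma|\le(1+c_2)n\big)\ge w\,p(r_n),$$
then $P(|\Gamma|=m)\ge w'p(r_n)/n$ for every even $m\in[(1-c_2)n,(1+2c_2)n]$.

Let $N$ be a large constant depending on $w$, and choose $L$ with $s(L)\asymp n/N$. By (2), $p(L)\le CN^{3/5}p(r_n)$. Choose the root bond uniformly in one box of the tiling of side $L$; this does not change the law of $|\Gamma|$. Call a box good if all crossing strands of its cell are $A$-smooth, as in Lemma 5(a). Resample $\Gamma$ in the kept cells that avoid the root's box.

Except on an event of probability $Cp(L)e^{-cN}$, the inequality $|\Gamma|\ge n$ implies that at least $k=\lfloor cN\rfloor$ chosen strands are smooth. There are three steps:

1. By (3), we may assume that $\Gamma$ has diameter at least $10L$, so that all its bonds are long.
2. By Lemma 2(c,d), it then visits at least $cN$ boxes, half of which are good.
3. A fixed fraction of these boxes is kept.

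Let $H$ be the event that there are $k$ smooth chosen strands. On $H$, leave the first $k$ unrevealed and reveal all the others. Let $\bar n$ be the resulting conditional mean of $|\Gamma|$. The conditional variance is at most $Cks(L)^2\le Cn^2/N$, and $P(H)\le Cp(L)$. By Chebyshev's inequality,
$$P\big(H,\ \big||\Gamma|-\bar n\big|>c_2n\big)\le Cc_2^{-2}N^{-2/5}p(r_n).$$
For large $N$, it follows that
$$P\big(H,\ |\bar n-n|\le2c_2n\big)\ge w\,p(r_n)/2.$$

On this event, each $m$ in the claim satisfies $|m-\bar n|\le4c_2n\le c_1ks(L)$, provided $c_2$ is a small enough constant, independent of $N$. Lemma 5(b) gives $m$ conditional probability at least $c(N)/s(L)$. This proves the claim.

It remains to find an initial window. By Lemma 2(a,b), with probability bounded below $\Lambda_{r_n}$ contains a graph with between $cn$ and $Cn$ bonds. Averaging over the root gives
$$P(cn\le|\Gamma|\le Cn)\ge c\,p(r_n).$$
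So the hypothesis of the claim holds at some $n'\in[cn,Cn]$.

Its conclusion at $n'$ gives the hypothesis, with a new $w$, throughout $[(1-c_2)n',(1+c_2/2)n']$. A bounded number of applications reaches $n$. Small even sizes have positive probability, being realized by rectangles. Finally, $r_n=n^{8/11+o(1)}$ by Lemma 1. ∎

**Proof of Theorem 2.** We may assume that $\varepsilon$ is small and $t>0$. Constants may now depend on $\varepsilon$.

*Line tension.* We adapt the concatenation argument for lattice animals [18]. For a finite connected even graph $g$, let $W(g)$ be the probability that it is a component of $\eta$. Then $l_n$ is the sum of $W(g)$ over translation classes of size $n$.

In finite volume, $W(g)$ is $v^{|g|}$ times the ratio of the HT partition functions without and with the bonds touching $g$. Adding a bond to a lattice multiplies its partition function by $1+v\langle\sigma_x\sigma_y\rangle$. By Griffiths' inequality, this factor increases with the set of bonds already present. Hence $W(g\cup g')\ge W(g)W(g')$ when $g$ and $g'$ share no bond and their union is connected.

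Identify the lexicographically last site of $g$ with the first site of $g'$. For given sizes this gluing is injective, so
$$l_{n+m}\ge l_n\,l_m.\tag{7}$$
Fekete's lemma gives the existence of $\theta$.

*Lower bound.* Put $n_0=t^{-11/8+\varepsilon/2}$. By Theorem 1 and (6), for a large constant $M$,
$$P(|\Gamma|=n,\ \Gamma\subset\Lambda_{Mr_n})\ge c\,r_n^{-2}.$$
For large $n\le n_0$, Lemma 6 applies on $\Lambda_{2Mr_n}$ with some exponent $\varepsilon'>0$. Together with (1), it gives $l_n(\beta)\ge c/(nr_n^2)$. The same bound is immediate for bounded $n$.

Any larger even $n$ is a sum of at most $3n/n_0$ even numbers in $[n_0/3,n_0]$. By (7), for small $t$,
$$l_n\ge\exp[-C(n/n_0)\log n_0]\ge\exp(-nt^{11/8-\varepsilon}).$$

*Upper bound for $n\le n_1:=t^{-11/8-\varepsilon/4}$.* Take $R=n^{8/11-\varepsilon/5}$. For large $n$, we have $t\le(6R)^{-1-\varepsilon'}$ for some $\varepsilon'>0$, and $s(R)\le n^{1-\varepsilon/4}$. Transfer (6) and (3) to $\beta$ by Lemma 6. The contribution of graphs inside $\Lambda_{3R}$ and the transfer errors are smaller than any power of $n$. Hence $l_n\le C/(nR^2)\le Cn^{-27/11+\varepsilon}$. In this range $nt^{11/8+\varepsilon}\le1$, as required.

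*Upper bound for $n>n_1$.* Put $R=t^{-1+\varepsilon/40}$ and $S=t^{-1-\varepsilon/40}$. The configuration $\eta$ is contained in the FK configuration at $\beta$.

Under any boundary condition at distance $2S$, the latter connects a box of side $S$ to distance $S$ with probability at most $CS^2e^{-ctS}$. This follows from the Simon–Lieb inequality [19] and the exact bound $\langle\sigma_0\sigma_x\rangle_\beta\le e^{-2(\beta^*-\beta)|x|_\infty}$ [20]. The probability tends to zero with $t$. Counting animals as in Lemma 2(d), $\Gamma$ therefore meets $k$ or more boxes of side $S$ with probability at most $Ce^{-k}$.

By Lemma 6, Cauchy–Schwarz and (1), the exponential moment in Lemma 2(a) stays bounded at scale $R$ under $P_\beta$, whatever the distant boundary condition. Thus some animal of $k$ boxes of side $S$ through the origin contains $n$ bonds that are long at scale $R$ with probability at most
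$$C^{k(S/R)^2}e^{-cn/s(R)}.$$
Graphs inside $\Lambda_{2R}$, whose bonds need not be long, contribute at most $Ce^{-cn/s(R)}$ by (3) and Lemma 6.

Choose $k$ to be a small multiple of $(n/s(R))(R/S)^2$. Since $s(R)\le t^{-11/8}$ for small $t$, we obtain
$$P_\beta(|\Gamma|\ge n)\le C\exp\!\big(-c\,n\,t^{11/8+\varepsilon/10}\big).$$
For $n>n_1$ and small $t$, this is at most $n^{-3}\exp(-nt^{11/8+\varepsilon})$, which completes the upper bound. Letting $n\to\infty$ in the two bounds gives $\theta=t^{11/8+o(1)}$. ∎

**Exponents.** Theorems 1 and 2 give $\tau_{\rm G}=27/11$ and $\sigma_{\rm G}=8/11$. Summing Theorem 2 over $n$ determines all moments of order $k\ge2$:
$$\sum_nn^kl_n=t^{\,2-11k/8+o(1)}.$$
Since $\sum_nnl_n$ is the bond density, the average graph size is
$$\chi_{\rm G}=\frac{\sum_nn^2l_n}{\sum_nnl_n}=t^{-3/4+o(1)}.$$
Thus $\gamma_{\rm G}=3/4$, to be compared with the estimate $0.740(4)$ of [2].

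The results concern the infinite lattice at and above the critical temperature, and they do not determine amplitudes. At the critical point, the only loss beyond constant factors is the $o(1)$ in the known two-arm exponent.

## References

[1] M. E. Fisher, Physics 3 (1967) 255.

[2] W. Janke and A. M. J. Schakel, *Geometrical phase transitions*, arXiv:cond-mat/0409267; Nucl. Phys. B 700 (2004) 385.

[3] B. Duplantier and H. Saleur, Phys. Rev. Lett. 61 (1988) 1521.

[4] C. Vanderzande and A. L. Stella, J. Phys. A 22 (1989) L445.

[5] D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen and S. Smirnov, C. R. Math. 352 (2014) 157.

[6] S. Benoist and C. Hongler, Ann. Probab. 47 (2019) 2049.

[7] V. Beffara, Ann. Probab. 36 (2008) 1421.

[8] H. Wu, *Alternating arm exponents for the critical planar Ising model*, arXiv:1605.00985.

[9] L. Köhler-Schindler and M. Lehmkuehler, *The fuzzy Potts model in the plane: scaling limits and arm exponents*, arXiv:2209.12529.

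[10] O. Garet, R. Marchand and I. Marcovici, arXiv:1607.01974.

[11] H. Duminil-Copin and I. Manolescu, *Planar random-cluster model: scaling relations*, arXiv:2011.15090.

[12] Y. Feng, *Near-critical Ising interfaces in the thermal direction: absolute continuity with respect to SLE$_3$*, arXiv:2610.32860.

[13] C. Borgs, J. T. Chayes, H. Kesten and J. Spencer, Commun. Math. Phys. 224 (2001) 153.

[14] G. Grimmett and S. Janson, *Random even graphs*, arXiv:0709.3039.

[15] J. van den Berg and R. Conijn, Electron. Commun. Probab. 17 (2012), no. 58; 18 (2013), no. 92.

[16] D. Chelkak, H. Duminil-Copin and C. Hongler, *Crossing probabilities in topological rectangles for the critical planar FK-Ising model*, arXiv:1312.7785.

[17] C. Hongler and S. Smirnov, Acta Math. 211 (2013) 191.

[18] H. Kunz and B. Souillard, J. Stat. Phys. 19 (1978) 77.

[19] B. Simon, Commun. Math. Phys. 77 (1980) 111; E. H. Lieb, ibid. 127.

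[20] B. M. McCoy and T. T. Wu, *The Two-Dimensional Ising Model*, Harvard University Press, 1973.
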